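\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\Zs}{\mathcal Z}
\newcommand{\bb}{\mathbf b}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Null controllability by finitely many forces]{Exact Null Controllability of the Navier--Stokes Equations by Finitely Many Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the incompressible Navier--Stokes equations with a force that ranges over a fixed finite dimensional space. On the two dimensional torus, four Fourier modes suffice to bring any flow exactly to rest, in any prescribed time and at any viscosity. The amplitudes are smooth up to and including the final time. In every dimension we determine all sets of modes with this property. In a bounded domain with no-slip walls, seven forces in two dimensions and twelve in three, supported in an arbitrarily small ball, bring small flows to rest in short time and all flows to rest in finite time. The proofs rest on a lower bound for the Malliavin matrix along specially built flows, which is strong enough to compete with the viscous damping.
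\end{abstract}

\maketitle

\section{Introduction}

We study a viscous incompressible fluid on which one can act through only finitely many fixed force profiles. The model case is the vorticity equation on $\T^2=(\R/2\pi\Z)^2$,
\begin{equation}\label{eq:vort}
\partial_t w+(\mathcal Kw)\cdot\nabla w=\nu\Delta w+f,\qquad w(0)=w_0 .
\end{equation}
Here $\nu>0$, $\mathcal K$ is the Biot--Savart operator, and $w_0$ lies in the space $\mathbb L^2$ of square integrable functions of mean zero. At each time $f$ is a combination of finitely many given Fourier modes.

Mattingly and Pardoux \cite{MP} showed that if the amplitudes of four well chosen modes are white noises, then every finite dimensional projection of $w(t)$ has a smooth positive density. Positivity comes from a deterministic counterpart, due to Agrachev and Sarychev \cite{AS1,AS2}: such a projection can be steered to any value. In Section 8 of \cite{MP} it is stressed that this is far from exact control of the whole solution, and that exact controllability in $\mathbb L^2$ fails because solutions are analytic in space. Smoothing does not, however, exclude null controllability, which is the natural form of exact control for a parabolic equation. Our first aim is to show that in this sense the same four forces control all of the modes at once.

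\begin{theorem}\label{thm:four}
For every $\nu>0$, $T>0$ and $w_0\in\mathbb L^2$ there are functions $h_1,\dots,h_4\in C^\infty([0,T])$ such that the solution of \eqref{eq:vort} with
\[
f=h_1(t)\sin x_1+h_2(t)\cos x_1+h_3(t)\sin(x_1+x_2)+h_4(t)\cos(x_1+x_2)
\]
satisfies $w(T)=0$.
\end{theorem}

This is a special case of Theorem \ref{thm:torus}, which gives a necessary and sufficient condition on the forced modes in every dimension $d\ge2$. The method also applies in the presence of walls, with forces that are localized as well as finite in number.

\begin{theorem}\label{thm:domain}
Let $d\in\{2,3\}$, let $\Omega\subset\R^d$ be a bounded connected open set with smooth boundary, and let $\omega\subset\Omega$ be open and nonempty. There is a space $F\subset C_c^\infty(\omega;\R^d)$, depending only on $\omega$, of dimension at most $7$ if $d=2$ and at most $12$ if $d=3$, such that the following holds for every $\nu>0$ and for the system
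\[
\partial_tu+(u\cdot\nabla)u+\nabla p=\nu\Delta u+\eta,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0 .
\]
\begin{enumerate}
\item If $T>0$ is small enough and $u_0\in H_0^1$ is divergence free with $\|\nabla u_0\|_{L^2}\le\exp(-T^{-7})$, then there is $\eta\in C^\infty([0,T];F)$ for which the strong solution starting from $u_0$ exists on $[0,T]$ and vanishes at time $T$.
\item From every divergence free initial velocity of finite energy, tangent to $\partial\Omega$, some Leray solution with a smooth $F$-valued force reaches rest in finite time.
\end{enumerate}
\end{theorem}

Earlier work falls into two groups. With finitely many forces one has approximate controllability and exact controllability of finite dimensional projections. See \cite{AS1,AS2} for $d=2$, Shirikyan \cite{Sh1,Sh2} and Nersesyan \cite{Ne} for $d=3$, and \cite{GHM} for a general framework. Agrachev \cite{Ag} asked whether such results persist when the forces are also localized in space, a question taken up on the torus by Nersesyan and Rissel \cite{NR}. In these arguments nothing bounds the control as the error tends to zero, so they do not lead to exact results.

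Exact controllability, on the other hand, is known when the force may be an arbitrary function on an open set. See Coron and Fursikov \cite{CF}, Fursikov and Imanuvilov \cite{FI2} and Imanuvilov \cite{Im}. Coron and Lissy \cite{CL} reduce the force to a single component, which still ranges over an infinite dimensional space. With finitely many forces the classical tool is the moment method \cite{FR}; see \cite{LX} for a recent use with degenerate noise. That method needs the reciprocals of the eigenvalues to be summable, which for second order equations confines it to one space dimension. To our knowledge, no null controllability theorem with a finite dimensional force was known for the Navier--Stokes equations, even for small data.

The effect is nonlinear, since on the torus the linearization at rest leaves every unforced mode untouched. Following Coron's return method \cite{Co}, we linearize about small flows that start and end at rest. We build such a flow along which the Malliavin matrix, or controllability Gramian, is at least $\exp(-CN^{3/2})$ on the frequencies below $N$. Viscosity damps the other frequencies at rate $\nu N^2$, and an iteration in the manner of Lebeau and Robbiano \cite{LR} then reaches rest in finite time.

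The flow is built in two steps. We first show that any one low frequency test function is detected by some short flow. On the torus this is a quantitative form of the recursion on Fourier modes in \cite{EM,MP,Ro}. In a domain we translate the fluid rigidly near a fixed actuator, which then behaves like the mobile actuators of \cite{Kh}; transport of controls by a reference flow is also central in \cite{NR}. We then combine polynomially many of these flows into one that detects all test functions. For this we use a determinant potential, a device familiar from online learning \cite{AK}.

Section \ref{sec:rep} sets up the linearized problem and states a criterion for null controllability. Section \ref{sec:hypo} verifies the criterion on the torus and treats large data. Section \ref{sec:local} verifies it in a bounded domain. The criterion is proved in Section \ref{sec:det}. After some concluding remarks, two appendices supply the estimates on the linearization and on Stokes eigenfunctions.

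\section{Representation of the linearized control problem}\label{sec:rep}

We work with the velocity. Let $\mathcal P$ be the Leray projection, $A=-\mathcal P\Delta$ the Stokes operator and $B(u,v)=\mathcal P(u\cdot\nabla)v$. The equation is
\begin{equation}\label{eq:ns}
\partial_tu+\nu Au+B(u,u)=\mathcal P\eta,\qquad \eta(t)\in F,
\end{equation}
where $F$ is a finite dimensional space of smooth vector fields. The state space $X$ is one of the following real Hilbert spaces.
\begin{itemize}
\item[(T)] On $\T^d$, $d\ge2$: the divergence free fields of mean zero in $H^s$, for a fixed integer $s>d/2+1$, with norm $\|A^{s/2}u\|_{L^2}$.
\item[(D)] In $\Omega$, $d\in\{2,3\}$: the divergence free fields in $H^1_0$, with norm $\|A^{1/2}u\|_{L^2}$.
\end{itemize}
We write $\|\cdot\|$ and $\ip\cdot\cdot$ for the norm and inner product of $X$. A solution is a mild solution in $C([0,T];X)$. Let $\Pi_N$ be the spectral projection of $A$ onto the eigenvalues at most $N^2$. In both settings
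\begin{equation}\label{eq:basic}
\dim\Pi_NX\le CN^d,\qquad
\|e^{-\nu tA}B(u,v)\|\le Ct^{-3/4}\|u\|\,\|v\|\quad(0<t\le1).
\end{equation}
The first bound is Weyl's. The second holds because $B$ maps $X\times X$ into $H^{s-1}$ in case (T), and into the dual of $D(A^{1/4})\subset L^3$ in case (D). For these and other standard facts see \cite{CoFo}. Constants $c,C>0$ may depend on $\nu$, the domain and the forces, but never on $N$.

Suppose that we are given a subspace $G\subset F\cap X$ and a set $\mathcal E\subset X$, closed under multiplication by real numbers, such that
\begin{equation}\label{eq:E}
b,\quad \Delta b,\quad (b\cdot\nabla)b\ \in F\qquad\text{for all }b\in\mathcal E .
\end{equation}
Fix a nonnegative $\chi\in C_c^\infty(0,1)$ of integral one. For a large real number $N$ put
\[
\delta=N^{-d-10},\qquad \theta=\exp(-\log^2N).
\]
Note that $\theta$ is smaller than any fixed power of $1/N$ once $N$ is large.

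A \emph{word} of length $n$ is a sequence $\bb=(b_1,\dots,b_n)$ in $\mathcal E$ with $\|b_i\|\le\theta$. Its \emph{flow} is
\[
\bar u(t)=\sum_{i=1}^n\chi(t/\delta-i+1)\,b_i,\qquad 0\le t\le n\delta .
\]
At most one term is nonzero at any time. By \eqref{eq:E}, $\bar u$ is therefore an exact solution of \eqref{eq:ns} that starts and ends at rest. Its force $\bar\eta=\partial_t\bar u-\nu\Delta\bar u+(\bar u\cdot\nabla)\bar u$ satisfies
\begin{equation}\label{eq:etabar}
\bar\eta\in C_c^\infty((0,n\delta);F),\qquad \|\bar\eta\|_{C^m}\le C_m\theta\delta^{-m-1}.
\end{equation}

Write $L_bz=B(b,z)+B(z,b)$. The linearization along $\bar u$ is
\begin{equation}\label{eq:lin}
\partial_tz+\nu Az+L_{\bar u(t)}z=f .
\end{equation}
Let $S_\bb=S_{b_n}\cdots S_{b_1}$ be its solution operator from time $0$ to time $n\delta$ when $f=0$. By Lemma \ref{l:lin}, if $n\delta\le1$ then
\begin{equation}\label{eq:S}
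\|S_\bb-e^{-\nu n\delta A}\|\le C\theta .
\end{equation}
During a step with $b_i=0$ we may apply a \emph{kick} $f=\delta^{-1}\chi(t/\delta-i+1)g$ with $g\in G$. At the end of that step it has added $Kg$ to $z$, where
\[
K=\int_0^1\chi(r)e^{-\nu\delta(1-r)A}\,dr .
\]
This operator is a function of $A$. It has norm at most one, and it is at least $\frac12$ on $\Pi_NX$.

\begin{definition}\label{def:det}
The pair $(\mathcal E,G)$ has the \emph{detection property} if the following holds for all large $N$. For every word $\bb$ of length at most $N^{d+5}$ and every unit vector $\phi\in\Pi_NX$, there are a word $\bb'$ of length at most $N^2$ and a unit vector $g\in G$ such that
\[
|\ip{S_\bb S_{\bb'}Kg}{\phi}|\ge\exp(-N^{3/2}).
\]
\end{definition}

Both $\bb'$ and $g$ may depend on $\bb$ and $\phi$, and this is what makes the property easy to verify. The following criterion is proved in Section \ref{sec:det}.

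\begin{theorem}\label{thm:crit}
Assume the detection property. For all small enough $T>0$ and all $u_0\in X$ with $\|u_0\|\le\exp(-T^{-7})$, there is $\eta\in C^\infty([0,T];F)$ such that the solution of \eqref{eq:ns} starting from $u_0$ exists on $[0,T]$ and satisfies $u(T)=0$. The control vanishes to infinite order at $0$ and at $T$. For each $m$, its $C^m$ norm tends to zero with $T$, uniformly in such $u_0$.
\end{theorem}

\section{Hypoellipticity on the torus}\label{sec:hypo}

\subsection{Assumptions and main result}

Let $\Zs\subset\Z^d\setminus\{0\}$ be finite, with $\Zs=-\Zs$. Let $F$ consist of all real divergence free fields with Fourier support in $\Zs$. The relevant condition is the following.
\begin{itemize}
\item[(H)] The set $\Zs$ generates the group $\Z^d$. If $d=2$, it also contains two vectors of different lengths.
\end{itemize}
For $d=2$ this is the bracket condition of \cite{MP}, in the form found by Hairer and Mattingly \cite{HM}. For $d=3$ it is the saturation condition of \cite{Ne}.

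\begin{theorem}\label{thm:torus}
For any $d\ge2$ and $\nu>0$ the following are equivalent.
\begin{enumerate}
\item Condition {\rm(H)} holds.
\item For every $T>0$ and $u_0\in X$ there is $\eta\in C^\infty([0,T];F)$ such that the solution of \eqref{eq:ns} starting from $u_0$ exists on $[0,T]$ and satisfies $u(T)=0$.
\item For every smooth $u_0\in X$ there are $T>0$ and $\eta\in L^2(0,T;F)$ with the same conclusion.
\end{enumerate}
\end{theorem}

The set $\Zs=\{\pm(1,0),\pm(1,1)\}$ satisfies (H), and the unforced solution of \eqref{eq:vort} is smooth at positive times. Hence Theorem \ref{thm:four} follows. In dimension three one may force the coordinate wave vectors, which gives twelve real amplitudes. No smallness of $u_0$ is assumed, so the control also prevents blow-up.

We take $G=F$, and we let $\mathcal E$ be the set of fields in $F$ whose Fourier support lies in a single pair $\{l,-l\}$. These are shear flows. They satisfy $(b\cdot\nabla)b=0$, so \eqref{eq:E} holds.

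\subsection{The structure of the nonlinearity}

We complexify $X$ and extend $B$ bilinearly. Put $V_k=\{qe^{ik\cdot x}:q\in\mathbb C^d,\ q\cdot k=0\}$ for $k\ne0$, and $V_0=\{0\}$. For $l\in\Zs$ and a real unit vector $p\perp l$, let $L_{l,p}=L_{pe^{il\cdot x}}$. Then
\begin{equation}\label{eq:inter}
L_{l,p}(qe^{ij\cdot x})=i\,\mathcal P\big[\big((p\cdot j)q+(q\cdot l)p\big)e^{i(j+l)\cdot x}\big].
\end{equation}
Call a step $j\to j+l$, with $l\in\Zs$, \emph{admissible} if $j$ and $l$ are linearly independent and $|j|\ne|l|$.

\begin{lemma}\label{l:step}
For each admissible step there is $p$ such that $L_{l,p}:V_j\to V_{j+l}$ is invertible, with inverse of norm at most $C|j|^2$.
\end{lemma}

\begin{proof}
Put $k=j+l$. Let $\perp$ denote a rotation by a right angle in the plane spanned by $j$ and $l$, and take $p=l^\perp/|l|$. If $q$ is normal to this plane, the amplitude in \eqref{eq:inter} is $i(p\cdot j)q$. If $q=j^\perp/|j|$, it is
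\begin{equation}\label{eq:plane}
i\,\frac{(l^\perp\cdot j)(|j|^2-|l|^2)}{|l|\,|j|\,|k|}\;\frac{k^\perp}{|k|}.
\end{equation}
Both $(l^\perp\cdot j)^2=|l|^2|j|^2-(l\cdot j)^2$ and $|j|^2-|l|^2$ are nonzero integers. Since $|j|/|k|$ is bounded above and below, the bound follows.
\end{proof}

\begin{lemma}\label{l:lattice}
Assume {\rm(H)}. There is $k_*\ne0$ with the following properties.
\begin{enumerate}
\item The space $V_{k_*}$ is spanned by finitely many vectors of the form $v$ or $L_{l_2,p_2}L_{l_1,p_1}v$, where $v\in V_{l_0}$ and $l_0,l_1,l_2\in\Zs$.
\item Every $k\ne0$ is reached from $k_*$ in at most $C|k|$ admissible steps.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find $k_*$ satisfying (1), together with $l_*\in\Zs$ not parallel to it, such that $k_*\cdot l_*\ge0$ and $|k_*|>|l_*|$.

Suppose that $\Zs$ contains two vectors of different lengths. Since $\Zs$ is not contained in a line, it contains two such vectors that are not parallel. Take these as $k_*$ and $\pm l_*$.

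Otherwise $d\ge3$ and all vectors of $\Zs$ have the same length. Choose independent $l_0,l_1,l_2\in\Zs$, with signs such that $l_0\cdot l_1\ge0$ and $j\cdot l_2\ge0$, where $j=l_0+l_1$. Then $|j|>|l_2|$. Choose a real vector $q$ normal to $l_0$ and $l_1$ with $q\cdot l_2\ne0$. By \eqref{eq:inter}, $qe^{ij\cdot x}$ is a multiple of $L_{l_1,p_1}(qe^{il_0\cdot x})$ when $p_1$ lies in the plane of $l_0$ and $l_1$.

Now apply $L_{l_2,p}$ to $qe^{ij\cdot x}$. If $p$ is normal to the plane of $j$ and $l_2$, the resulting amplitude is $i(q\cdot l_2)p$. This gives all amplitudes normal to that plane. If $p$ lies in the plane, the resulting amplitude has a nonzero component in the plane. Indeed $q$ has one, because $q\cdot l_2\neq0$, and \eqref{eq:plane} applies. Thus $k_*=j+l_2$ and $l_*=l_2$ have the required properties.

We turn to (2). Let $M=\max_{l\in\Zs}|l|$. Each coordinate vector is a sum of at most $R_0$ elements of $\Zs$, for some $R_0$. Let $Q$ be the cube $[-(R_0+3)M,(R_0+3)M]^d$. The steps along the ray $k_*+nl_*$, $n\ge0$, are admissible and lead out of $Q$. Given $k$, choose $l\in\Zs$ not parallel to $k$ with $k\cdot l\ge0$. The steps $k+nl\to k+(n-1)l$, $n\ge1$, are admissible, and a bounded number of them lead from outside $Q$ to $k$.

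It remains to join two points $j,j'$ outside $Q$. Since $d\ge2$, they are joined outside $Q$ by a nearest neighbour path of length at most $C(|j|+|j'|)$. Replace each of its steps by at most $R_0$ steps in $\Zs$. All points of the new path have norm greater than $3M$. A step $y\to y+l$ can then fail to be admissible only if $y$ is parallel to $l$. In that case replace it by the three steps $l',l,-l'$, where $l'\in\Zs$ is not parallel to $l$. These three steps are admissible.
\end{proof}

\subsection{Detection of the low modes}

Lemma \ref{l:lattice} suggests passing information down a path of $O(N)$ modes, at a modest loss in each step. After a few steps the signal is much smaller than the other coefficients of the test function, so approximate identities would not suffice. Averaging over the phase of the shear removes those other coefficients exactly.

\begin{proposition}\label{p:torus}
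Under {\rm(H)} the detection property holds.
\end{proposition}

\begin{proof}
For $|\zeta|=1$ let $b(\zeta)=c_0\theta(\zeta e^{il\cdot x}+\bar\zeta e^{-il\cdot x})p$, where the constant $c_0$ is such that $\|b(\zeta)\|\le\theta$ for all $l\in\Zs$. Define
\[
\bar S_{l,p}=\int_{|\zeta|=1}\bar\zeta\,S_{b(\zeta)}\,d\zeta ,
\]
with the uniform probability measure on the circle. Conjugation by the translation $v\mapsto v(\cdot+a)$ turns $S_{b(\zeta)}$ into $S_{b(\zeta e^{il\cdot a})}$. It therefore multiplies $\bar S_{l,p}$ by $e^{il\cdot a}$. Since $a$ is arbitrary,
\begin{equation}\label{eq:exact}
\bar S_{l,p}V_j\subset V_{j+l}.
\end{equation}
For $v\in V_j$ with $|j|\le CN$, the expansion in Lemma \ref{l:lin} gives
\begin{equation}\label{eq:expand}
\bar S_{l,p}v=-c_0\theta\delta\,\big(\gamma L_{l,p}v+O(\theta/\delta)\|v\|\big),
\end{equation}
where $\gamma=\int_0^1\chi(r)\exp\big(-\nu\delta[(1-r)|j+l|^2+r|j|^2]\big)dr=1+o(1)$.

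Let $\bb$ and $\phi$ be as in Definition \ref{def:det}, and put $\psi=S_\bb^*\phi$. The duration of $\bb$ is at most $N^{-5}$, so \eqref{eq:S} gives $\|\Pi_N\psi\|\ge\frac12$. Hence the component $\psi_k$ of $\psi$ in some $V_k$, with $|k|\le N$, has norm at least $cN^{-d/2}$.

Join $k_*$ to $k$ by at most $CN$ admissible steps, and choose $p$ for each of them by Lemma \ref{l:step}. By \eqref{eq:exact} and \eqref{eq:expand}, each corresponding operator $\bar S_{l,p}:V_j\to V_{j+l}$ is invertible, with inverse of norm at most $CN^2/(\theta\delta)\le\theta^{-2}$. Their product $R:V_{k_*}\to V_k$ thus satisfies $\|R^*\psi_k\|\ge\theta^{CN}$.

Next replace $L_{l,p}$ by $\bar S_{l,p}$ in the finitely many vectors of Lemma \ref{l:lattice}(1). The new vectors lie in $V_{k_*}$. After division by the appropriate power of $-c_0\theta\delta$, they converge to the old ones as $N\to\infty$. So one of them has inner product at least $\theta^5\|R^*\psi_k\|$ in modulus with $R^*\psi_k$. Altogether we have found $n\le CN$, $l_0\in\Zs$ and a unit vector $v\in V_{l_0}$ with
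\[
|\ip{\bar S_{l_n,p_n}\cdots\bar S_{l_1,p_1}v}{\psi}|\ge\exp(-CN\log^2N).
\]
Here \eqref{eq:exact} allowed us to replace $\psi_k$ by $\psi$.

The inner product is an average over independent phases $\zeta_1,\dots,\zeta_n$. For some choice of these phases, the word $\bb'=(b_1(\zeta_1),\dots,b_n(\zeta_n))$ therefore satisfies the same lower bound for $|\ip{S_{\bb'}v}{\psi}|$. Finally, $K$ is invertible on $G$ with inverse of norm at most $2$. Taking for $g$ the normalized real or imaginary part of $K^{-1}v$ loses only a constant factor.
\end{proof}

\subsection{Proof of Theorem \ref{thm:torus}}

Clearly (2) implies (3).

\emph{Proof that {\rm(1)} implies {\rm(2)}.} After a short unforced evolution we may assume that $u_0$ is smooth. By Proposition \ref{p:torus} and Theorem \ref{thm:crit}, it suffices to bring $u_0$ arbitrarily close to zero in arbitrarily short time. Results of this kind are known \cite{AS2,Sh1,Ne}. We give a short proof by the scaling argument of \cite{GHM,Ne}, in the form needed here.

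For smooth $u,v$ write $u\rightsquigarrow v$ if, for every $\varepsilon>0$, some control in $C_c^\infty((0,t);F)$ with $t\le\varepsilon$ steers $u$ to within $\varepsilon$ of $v$ in $X$. This relation is transitive, by continuous dependence on the initial state. For $b\in\mathcal E$, the linearized Euler equation $\partial_tz+L_bz=0$ generates a group $\exp(-tL_b)$ on every Sobolev space. We claim that
\begin{equation}\label{eq:moves}
u\rightsquigarrow u+g\quad(g\in F),\qquad u\rightsquigarrow\exp(-L_b)u\quad(b\in\mathcal E).
\end{equation}

To see this, let $\bar u=\varepsilon^{-1}\chi(t/\varepsilon)b$ and use the force $\partial_t\bar u-\nu\Delta\bar u+\varepsilon^{-1}\chi(t/\varepsilon)g$ on $[0,\varepsilon]$. The solution is $\bar u(t)+z(t/\varepsilon)$, where
\[
\partial_rz=-\chi L_bz+\chi g+\varepsilon\big(\nu\Delta z-B(z,z)\big),\qquad z(0)=u .
\]
Let $z^0$ be the smooth solution for $\varepsilon=0$, and put $y=z-z^0$. The usual bounds $|\ip{B(a,y)}{y}|\le C\|a\|\|y\|^2$ and $\|B(y,a)\|\le C\|y\|\|a\|_{H^{s+1}}$ give
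\[
\frac{d}{dr}\|y\|^2\le C\|y\|^2+C\varepsilon(\|y\|+\|y\|^3),\qquad y(0)=0 .
\]
Thus, for small $\varepsilon$, $z$ exists on $[0,1]$ and $\|y\|\le C\varepsilon$. The cases $b=0$ and $g=0$ give \eqref{eq:moves}.

Let $\mathcal S$ be any finite product of operators $\exp(-L_b)$. Its inverse is again such a product, so
\[
u\rightsquigarrow\mathcal S^{-1}u\rightsquigarrow\mathcal S^{-1}u+g\rightsquigarrow u+\mathcal Sg .
\]
Hence $u\rightsquigarrow u+v$ for all $v$ in the span $Y$ of the vectors $\mathcal Sg$. Differentiating in the amplitudes of the shears shows that the closure of $Y$ contains every $L_{b_n}\cdots L_{b_1}g$. By multilinearity and Lemmas \ref{l:step} and \ref{l:lattice}, its complexification contains every $V_k$. So $Y$ is dense, and we may take $v$ close to $-u_0$.

\emph{Proof that {\rm(3)} implies {\rm(1)}.} We use backward uniqueness \cite{BT} in the following form. If $y\in C([0,T];H^2)\cap H^1(0,T;L^2)$ satisfies
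\begin{equation}\label{eq:bu}
\|\partial_ty+\nu Ay\|_{L^2}\le C\|y\|_{H^1},\qquad y(T)=0,
\end{equation}
then $y\equiv0$. Let $u$ be a controlled solution with $u(T)=0$, and suppose that (H) fails.

If $\Zs$ generates a proper subgroup, there is $a\notin2\pi\Z^d$ with $l\cdot a\in2\pi\Z$ for all $l\in\Zs$. Then $u$ and $u(\cdot+a)$ have the same force, and their difference satisfies \eqref{eq:bu}. Hence $u_0=u_0(\cdot+a)$.

If $d=2$ and all vectors of $\Zs$ have the same length, then $B(v,v)=0$ for $v\in F$. Let $v$ be the projection of $u$ onto $F$. Then $\partial_t(u-v)+\nu A(u-v)$ is the component of $B(v,v)-B(u,u)$ orthogonal to $F$. So $u-v$ satisfies \eqref{eq:bu}, and $u_0\in F$.

In both cases some smooth initial states are excluded. \qed

\subsection{A consequence for random forcing}

Approximate controllability shows that noise can bring the fluid into any ball around rest, at a large deviation cost that may diverge as the ball shrinks. Theorem \ref{thm:torus} says exactly when the cost stays bounded.

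\begin{corollary}
Let $d=2$ and $T>0$. Let $w^\varepsilon$ solve \eqref{eq:vort} when the amplitudes of the real Fourier modes with wave vectors in $\Zs$ are independent white noises multiplied by $\sqrt\varepsilon$. Then
\[
\lim_{r\to0}\ \liminf_{\varepsilon\to0}\ \varepsilon\log\mathbb P\big(\|w^\varepsilon(T)\|_{L^2}<r\big)>-\infty
\]
for every $w_0\in\mathbb L^2$ if and only if {\rm(H)} holds.
\end{corollary}

\begin{proof}
The solution at time $T$ is a continuous function of the Brownian path \cite[Section 2]{MP}. By Schilder's theorem and the contraction principle \cite{DZ}, $w^\varepsilon(T)$ satisfies a large deviation principle. Its rate function $I(w)$ is the infimum of $\frac12\|h\|_{L^2}^2$ over the amplitudes $h$ that steer $w_0$ to $w$ in time $T$. Since $I$ is lower semicontinuous, the limit above equals $-I(0)$. Now apply Theorem \ref{thm:torus}.
\end{proof}

\section{Forces supported in a small ball}\label{sec:local}

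We now work in setting (D). Write $\BB_r$ for the ball of radius $r$ about the origin, and assume that $\overline{\BB_{5R}}\subset\omega$. Let $\mathbf n_1,\dots,\mathbf n_d$ be the coordinate vectors. For a scalar function $f$, the field
\[
D_{ij}f=(\partial_jf)\mathbf n_i-(\partial_if)\mathbf n_j
\]
is divergence free. We write $\curl\phi=(\partial_i\phi_j-\partial_j\phi_i)_{i<j}$.

For each $i$ choose a divergence free field $\beta_i\in C_c^\infty(\BB_{5R};\R^d)$ equal to $\mathbf n_i$ on $\BB_{4R}$. For instance, apply $D_{ij}$, with $j\ne i$, to $x_j$ times a cutoff.

Next choose a radial $\psi\in C_c^\infty(\BB_R)$ whose Fourier transform, regarded as a function of the radius, satisfies
\begin{equation}\label{eq:psi}
\hat\psi(\rho)\ge ce^{-C\rho}\qquad(\rho\ge0).
\end{equation}
To construct it, let $\psi_1\in C_c^\infty(\BB_{R/2})$ be radial with integral one, and set
\[
\psi(x)=\sum_{n\ge0}e^{-2^n}2^{nd}(\psi_1*\psi_1)(2^nx).
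\]
Then $\hat\psi(\rho)=\sum_ne^{-2^n}\hat\psi_1(2^{-n}\rho)^2$. The first term for which $2^{-n}\rho$ is below a small fixed constant gives \eqref{eq:psi}.

Let $G$ be the span of the fields $g_{ij}=D_{ij}\psi$, $i<j$, and let $\mathcal E=\bigcup_i\R\beta_i$. Let $F$ be spanned by $G$ and the fields $\beta_i$, $\Delta\beta_i$, $(\beta_i\cdot\nabla)\beta_i$. Then \eqref{eq:E} holds, and $\dim F\le3d+d(d-1)/2$, which is $7$ or $12$.

The flow $\bar u$ of a word is spatially constant on $\BB_{4R}$. We call $a=\int\bar u(t,0)\,dt$ its \emph{displacement}. Over short times such a flow simply moves the actuator.

\begin{lemma}\label{l:move}
Let $\bar u$ be the flow of a word, possibly preceded by a period of rest, of total duration $t\le2N^{-5}$ and displacement $a$. Let $S$ be the solution operator of \eqref{eq:lin} over this period. For large $N$,
\[
\|Sg_{ij}-e^{-\nu tA}[g_{ij}(\cdot-a)]\|\le\exp(-N^4).
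\]
\end{lemma}

\begin{proof}
Let $\alpha(r)$ be a path in $\BB_R$ with $\dot\alpha(r)=\bar u(r,0)$. Let $\psi_r=e^{\nu r\Delta}\psi$ be the heat evolution in $\R^d$. Take $\Theta\in C_c^\infty(\BB_{4R})$ equal to one on $\BB_{3R}$, and put
\[
\tilde z(r)=D_{ij}\big[\Theta\,\psi_r(\cdot-\alpha(r))\big]\in X .
\]
On the support of $\tilde z$ we have $\bar u=\dot\alpha$ and $\nabla\bar u=0$. Thus $L_{\bar u}\tilde z=\dot\alpha\cdot\nabla\tilde z$ and $A\tilde z=-\Delta\tilde z$. So $\tilde z$ solves \eqref{eq:lin} with
\[
f=D_{ij}\big([\dot\alpha\cdot\nabla-\nu\Delta,\Theta]\,\psi_r(\cdot-\alpha)\big).
\]
This field is divergence free and supported in $\BB_{4R}\setminus\BB_{3R}$, at distance at least $R$ from the support of $\psi(\cdot-\alpha)$. The Gaussian decay of the heat kernel gives $\|f(r)\|\le Ce^{-c/r}$. By Lemma \ref{l:lin}, $\tilde z(t)$ is within $Ce^{-cN^5}$ of $S[g_{ij}(\cdot-\alpha(0))]$.

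Apply this once to $\bar u$ with $\alpha(0)=0$, and once to the zero flow with $\alpha\equiv a$. Both paths stay in $\BB_R$, because $|\dot\alpha|\le C\theta$. The field $\tilde z(t)$ is the same in the two cases, and the lemma follows.
\end{proof}

\begin{proposition}\label{p:domain}
The pair $(\mathcal E,G)$ has the detection property.
\end{proposition}

\begin{proof}
Let $\bb$ and $\phi$ be as in Definition \ref{def:det}, and let $a_0$ be the displacement of $\bb$. Then $|a_0|\le C\theta$. Consider the words $\bb'=(c_1\beta_1,\dots,c_d\beta_d)$ with $|c_i|\le\theta/\|\beta_i\|$. They all have the same length, and their displacements are $\delta(c_1,\dots,c_d)$. So the total displacement $a$ of $\bb'$ and $\bb$ can be any point of the cube $|a-a_0|_\infty\le\theta^2$, while the total duration $t$ is fixed.

Insert the definition of $K$ and apply Lemma \ref{l:move} under the integral. This gives
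\begin{equation}\label{eq:obs}
\ip{S_\bb S_{\bb'}Kg_{ij}}{\phi}=\int g_{ij}(x-a)\cdot\phi'(x)\,dx+O(e^{-N^4}),
\qquad \phi'=AKe^{-\nu tA}\phi .
\end{equation}
Here $\phi'\in\Pi_NX$ and $\|\phi'\|\ge c$. After an integration by parts, the integral is the $(i,j)$ component of $\int\psi(x-a)\curl\phi'(x)\,dx$.

The curl $\xi$ of a Stokes eigenfunction with eigenvalue $\lambda$ satisfies $-\Delta\xi=\lambda\xi$. Its spherical means about $a$ form the regular radial solution of this equation with value $\xi(a)$ at the center. Therefore
\[
\int\psi(x-a)\xi(x)\,dx=\hat\psi(\sqrt\lambda)\,\xi(a).
\]
It follows that the integral in \eqref{eq:obs} is the $(i,j)$ component of $\curl\phi''(a)$, where $\phi''=\hat\psi(A^{1/2})\phi'$. By \eqref{eq:psi}, $\phi''\in\Pi_NX$ has norm at least $ce^{-CN}$. Lemma \ref{l:vort} provides a point $a$ of the cube at which $|\curl\phi''(a)|\ge c\exp(-CN-N^{10/7})$. Since $10/7<3/2$, this suffices.
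\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
Part (1) follows from Proposition \ref{p:domain} and Theorem \ref{thm:crit}. For part (2), an unforced Leray solution satisfies $\int_0^\infty\|\nabla u\|_{L^2}^2\,dt<\infty$. At some time it is therefore small enough for part (1) to apply. From that time on we continue it by the controlled strong solution.
\end{proof}

\section{A determinant lemma}\label{sec:det}

This section proves Theorem \ref{thm:crit}, so we assume the detection property throughout. The first step is to find a single word that detects all the low modes. Put $\kappa=\frac12\exp(-N^{3/2})$.

\begin{lemma}\label{l:gram}
For large $N$ there are a word of length at most $N^{d+5}$, a set of $m\le N^{d+2}$ steps at which its entry is zero, and unit vectors $g_1,\dots,g_m\in G$ with the following property. Let $y_j$ be the final value of the solution of \eqref{eq:lin} produced, from zero initial data, by the kick $g_j$ at the $j$-th of these steps. Then
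\begin{equation}\label{eq:gram}
\sum_{j=1}^m\ip{y_j}{\phi}^2\ge\kappa^2\|\phi\|^2\qquad\text{for all }\phi\in\Pi_NX .
\end{equation}
\end{lemma}

The left side of \eqref{eq:gram} is a discrete version of the quadratic form of the Malliavin matrix in \cite[Section 2]{MP}.

\begin{proof}
We build the word backwards in time, starting from the empty word. Suppose that after $i$ rounds we have a word $\bb$ and vectors $y_1,\dots,y_i$. On $\Pi_NX$ define
\[
M_i=\kappa^2I+\sum_{j\le i}\Pi_Ny_j\otimes\Pi_Ny_j .
\]
If \eqref{eq:gram} holds with $m=i$, we stop. Otherwise there is a unit vector $\phi\in\Pi_NX$ with $\ip{M_i\phi}{\phi}<2\kappa^2$. The detection property gives $\bb'$ and $g_{i+1}$ such that $y_{i+1}=S_\bb S_{\bb'}Kg_{i+1}$ satisfies $|\ip{y_{i+1}}{\phi}|\ge2\kappa$.

We replace $\bb$ by $(0,\bb',\bb)$ and reserve its first step for the kick $g_{i+1}$. The new steps precede all the kicks chosen so far, so $y_1,\dots,y_i$ do not change. As long as $i\le N^{d+2}$, the word has length at most $i(N^2+1)\le N^{d+5}$, so the construction can continue.

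With $y=\Pi_Ny_{i+1}$, the Cauchy--Schwarz inequality gives
\[
\frac{\det M_{i+1}}{\det M_i}=1+\ip{M_i^{-1}y}{y}\ge1+\frac{\ip y\phi^2}{\ip{M_i\phi}\phi}\ge3 .
\]
On the other hand $\|y_j\|\le2$, so $\|M_i\|\le1+4i$. With $n=\dim\Pi_NX\le CN^d$ we obtain
\[
3^i\kappa^{2n}\le\det M_i\le(1+4i)^n .
\]
For $i\le N^{d+2}$ this forces $i\le CN^{d+3/2}$. Hence the construction stops before round $N^{d+2}$.
\end{proof}

The next proposition is one stage of the iteration. Put
\[
\varepsilon_N=\exp(-N^{5/3}),\qquad T_N=2N^{-1/4}.
\]

\begin{proposition}\label{p:stage}
Let $N$ be large and $\|u_0\|\le\varepsilon_N$. There is $\eta\in C_c^\infty((0,T_N);F)$ such that the solution of \eqref{eq:ns} starting from $u_0$ exists on $[0,T_N]$ and
\[
\|u(T_N)\|\le\varepsilon_{4N/3},\qquad \sup_t\|u(t)\|\le C\theta,\qquad
\|\eta\|_{C^k}\le C_k\theta\delta^{-k-1}\quad(k\ge0).
\]
\end{proposition}

\begin{proof}
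Let $\bb$ be the word of Lemma \ref{l:gram}, and let $t_1\le N^{-5}$ be its duration. Extend its flow $\bar u$ by zero to $[0,T_N]$. By \eqref{eq:gram}, the map $c\mapsto\sum_jc_j\Pi_Ny_j$ from $\R^m$ to $\Pi_NX$ has a right inverse of norm at most $1/\kappa$. So we can choose $c$ with
\[
\Pi_N\Big(S_\bb u_0+\sum_jc_jy_j\Big)=0,\qquad |c|\le2\varepsilon_N/\kappa .
\]
Let $f$ be the sum of the kicks $c_jg_j$, and let $z$ solve \eqref{eq:lin} with $z(0)=u_0$. Then $\Pi_Nz(t_1)=0$, and Lemma \ref{l:lin} gives
\[
\sup_t\|z(t)\|\le2\varepsilon_N+2\sqrt m\,|c|\le\sigma,\qquad \sigma:=\exp(-N^{5/3}+2N^{3/2}).
\]
After time $t_1$, $z$ solves the unforced Stokes equation and has no modes in $\Pi_NX$. Since $T_N-t_1\ge N^{-1/4}$,
\[
\|z(T_N)\|\le\sigma\exp(-\nu N^{7/4}).
\]

Now take $\eta=\bar\eta+f$. The solution of \eqref{eq:ns} is $u=\bar u+z+y$, where $y$ solves \eqref{eq:rem} below. Lemma \ref{l:lin} shows that $y$ exists on $[0,T_N]$ with $\sup_t\|y(t)\|\le C\sigma^2$. Since $(4/3)^{5/3}<2$, for large $N$ we have
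\[
\|u(T_N)\|\le\sigma\exp(-\nu N^{7/4})+C\sigma^2\le\varepsilon_{4N/3}.
\]
The other bounds follow from \eqref{eq:etabar} and from $|c|\le\sigma\le\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Put $N_j=(4/3)^jN_0$, and choose $N_0$ so that $\sum_{j\ge0}T_{N_j}=T$. Then $N_0=CT^{-4}$. For small $T$ this number is large, and
\[
\varepsilon_{N_0}=\exp(-C'T^{-20/3})\ge\exp(-T^{-7}).
\]
Apply Proposition \ref{p:stage} successively with $N=N_0,N_1,\dots$. This defines a smooth control and a solution on $[0,T)$.

For each $k$, $\theta\delta^{-k-1}\to0$ as $N\to\infty$. Hence $u(t)$ and every derivative of $\eta(t)$ tend to zero as $t\to T$. So $\eta$ extends smoothly to $[0,T]$ and vanishes to infinite order at $T$. The function $u$ extends to a solution on $[0,T]$ with $u(T)=0$. The same bounds show that $\|\eta\|_{C^k}\to0$ as $T\to0$.
\end{proof}

\section{Conclusion}

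On the torus, the bracket condition that yields densities for finite dimensional projections is equivalent to exact null controllability of the whole fluid. In a bounded domain, a fixed number of localized forces is enough, whatever the viscosity and the geometry. Since the fluid can wait at rest, any state on the torus that can be reached from rest in time less than $T$ can be reached exactly at time $T$ from every initial state.

Several questions remain. We have not proved controllability to an arbitrary trajectory. The flows of Section \ref{sec:rep} are exact solutions only when superposed on the fluid at rest, and a new idea is needed around other solutions. In a bounded domain we do not treat large data in short time, nor the approximate controllability asked for in \cite{Ag}. Finally, the numbers of forces in Theorem \ref{thm:domain} and the exponent in $\exp(-T^{-7})$ have not been optimized.

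\appendix

\section{Estimates on the linearization}

\begin{lemma}\label{l:lin}
Let $t\le1$, and let $\bar u\in C([0,t];X)$ satisfy $\sup\|\bar u\|\le\theta\sup\chi$. For large $N$ the following hold.
\begin{enumerate}
\item Solutions of \eqref{eq:lin} satisfy $\sup\|z\|\le2\big(\|z(0)\|+\int_0^t\|f\|\,dr\big)$.
\item The solution operator of \eqref{eq:lin} with $f=0$ is
\[
e^{-\nu tA}-\int_0^te^{-\nu(t-r)A}L_{\bar u(r)}e^{-\nu rA}\,dr+O(\theta^2)
\]
in operator norm, and the integral is $O(\theta)$.
\item If $z\in C([0,t];X)$ and $\sup\|z\|\le\sigma\le\theta$, then
\begin{equation}\label{eq:rem}
\partial_ty+\nu Ay+L_{\bar u}y+B(z+y,z+y)=0,\qquad y(0)=0,
\end{equation}
has a solution on $[0,t]$ with $\sup\|y\|\le C\sigma^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:basic}, the bilinear map
\[
\mathcal N(u,v)(r)=\int_0^re^{-\nu(r-r')A}B(u(r'),v(r'))\,dr'
\]
is bounded on $C([0,t];X)$, uniformly in $t\le1$. Hence $\mathcal L=\mathcal N(\bar u,\cdot)+\mathcal N(\cdot,\bar u)$ has norm at most $C\theta\le\frac12$. Parts (1) and (2) follow from Duhamel's formula and the Neumann series for $(I+\mathcal L)^{-1}$. For (3), the map $y\mapsto-(I+\mathcal L)^{-1}\mathcal N(z+y,z+y)$ is a contraction of a ball of radius $C\sigma^2$.
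\end{proof}

\section{Estimates on sums of Stokes eigenfunctions}

Chaves-Silva and Lebeau \cite{CSL} proved a sharp spectral inequality for the velocity. We need an inequality for the vorticity, observed on a very small cube, but we can afford a worse exponent. Observation through the curl appears in a parabolic setting in \cite{Gu}. The power $N^{4/3}$ below is the usual one for bounded potentials \cite{Me}.

We use the elliptic Carleman estimate with the weight of Fursikov and Imanuvilov \cite{FI1}. For any ball $\BB\Subset\Omega$ there is $\varphi\in C^\infty(\overline\Omega)$, with
\[
c\dist(x,\partial\Omega)\le\varphi(x)\le C\dist(x,\partial\Omega),
\]
such that for all large $\tau$ and all $v\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:carl}
\tau^3\|e^{\tau\varphi}v\|_{L^2}^2\le C\|e^{\tau\varphi}\Delta v\|_{L^2}^2+C\tau^3\|e^{\tau\varphi}v\|_{L^2(\BB)}^2 .
\end{equation}

\begin{lemma}\label{l:vort}
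In the setting of Section \ref{sec:local} there is $\rho>0$ such that, for large $N$, all $\phi\in\Pi_NX$ and all $|a_0|\le\rho/4$,
\[
\sup_{|a-a_0|_\infty\le\theta^2}|\curl\phi(a)|\ge\exp(-N^{10/7})\,\|\phi\| .
\]
\end{lemma}

\begin{proof}
Let $\|\phi\|=1$, and put $\xi_m=(2N^2)^{-m}\curl A^m\phi$ for $m\ge0$. For $v\in X$ we have $\|\curl v\|_{L^2}=\|v\|$, and for $v\in D(A)$ we have $\|v\|_{H^2}\le C\|Av\|_{L^2}$. Since the curl annihilates the pressure,
\[
\|\xi_0\|_{L^2}=1,\quad \|\xi_m\|_{L^2}\le2^{-m},\quad \|\xi_m\|_{H^1}\le CN2^{-m},\quad -\Delta\xi_m=2N^2\xi_{m+1}.
\]

\emph{Step 1: from $\Omega$ to a fixed ball $\BB$.} The trace inequality on the surfaces parallel to $\partial\Omega$ gives, for small $h$,
\[
\int_{\{\varphi\le2h\}}|\xi_0|^2\le Ch\|\xi_0\|_{L^2}\|\xi_0\|_{H^1}\le ChN .
\]
Take $h=c/N$, with $c$ so small that this is at most $\frac12$. Let $\Theta$ be a smooth function of $\varphi/h$, with values in $[0,1]$, which vanishes for $\varphi\le h/2$ and equals one for $\varphi\ge h$. Then
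\[
\Sigma:=\sum_{m\ge0}\|e^{\tau\varphi}\Theta\xi_m\|_{L^2}^2\ge\tfrac12e^{4\tau h}.
\]
The commutator $[\Delta,\Theta]\xi_m$ is supported in $\{\varphi\le h\}$ and has $L^2$ norm at most $CN^22^{-m}$. Apply \eqref{eq:carl} to the components of $\Theta\xi_m$ and sum over $m$. This gives
\[
\tau^3\Sigma\le CN^4\Sigma+CN^4e^{2\tau h}+C\tau^3e^{C\tau}\sum_m\|\xi_m\|_{L^2(\BB)}^2 .
\]
Choose $\tau=C_0N^{4/3}$ with $C_0$ large. Since $\Sigma\ge\frac12e^{2\tau h}$, the first two terms on the right are absorbed by the left side. Thus $\sum_m\|\xi_m\|^2_{L^2(\BB)}\ge\exp(-CN^{4/3})$. As $\|\xi_m\|_{L^2}\le2^{-m}$, we conclude, after enlarging $C$, that
\begin{equation}\label{eq:ball}
\|\xi_m\|_{L^2(\BB)}\ge\exp(-CN^{4/3})\qquad\text{for some }m\le CN^{4/3}.
\end{equation}

\emph{Step 2: from the ball to the cube.} The function $(y,x)\mapsto\curl(\cosh(yA^{1/2})\phi)(x)$ is harmonic in $(-1,1)\times\Omega$, with $L^2$ norm at most $2e^N$. By interior estimates for harmonic functions, $\xi_0$ extends holomorphically to a fixed complex neighbourhood of $\overline{\BB_R}$, where it is bounded by $Ce^N$.

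For $a_0\in\BB_R$ let $P_r=\{z\in\mathbb C^d:|z-a_0|_\infty\le r\}$. Let $q$ be the Taylor polynomial of $\xi_0$ at $a_0$ of degree less than $n$. There is $C_1\ge1/R$, with $C_1\ge1$, such that
\[
\sup_{P_r}|\xi_0-q|\le Ce^N(C_1r)^n\qquad\text{whenever }C_1r\le\tfrac12 .
\]
Put $r=\theta^2$, and let $Q=P_r\cap\R^d$ be the cube in the statement. Chebyshev's growth bound for polynomials, applied first on real lines through $a_0$ and then in each complex variable, gives
\[
\sup_{P_\rho}|q|\le(C_2\rho/r)^n\sup_Q|q|\qquad(\rho\ge r),
\]
where $C_2\ge1$ depends only on $d$. Fix $\rho=1/(2C_1C_2)$. The last two displays yield
\begin{equation}\label{eq:three}
\sup_{P_\rho}|\xi_0|\le\theta^{-2n}\sup_Q|\xi_0|+Ce^N2^{-n}.
\end{equation}

Now use Step 1 with $\BB=\BB_{\rho/4}$, and let $|a_0|\le\rho/4$. Since $|\xi_m|=(2N^2)^{-m}|\Delta^m\xi_0|$, Cauchy's estimates give
\[
\sup_\BB|\xi_m|\le d^m(2m)!\,(2/\rho)^{2m}\sup_{P_\rho}|\xi_0| .
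\]
Together with \eqref{eq:ball}, this shows that $\sup_{P_\rho}|\xi_0|\ge\exp(-CN^{4/3}\log N)$. Take $n=\lceil N^{7/5}\rceil$ in \eqref{eq:three}. The last term there is then negligible, and
\[
\sup_Q|\xi_0|\ge\exp(-CN^{7/5}\log^2N)\ge\exp(-N^{10/7}).\qedhere
\]
\end{proof}

\end{document}
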